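\documentclass[10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Regularizing effects for nonconvex Hamilton-Jacobi PDEs]{Regularizing effects and strong convergence of gradients for nonconvex Hamilton-Jacobi PDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the equation $\partial_tu+H(Du)=\eps\Delta u$ damps the oscillations of $Du$, uniformly in $\eps\geq0$, for nonconvex Hamiltonians in several space variables. The result covers generic smooth Hamiltonians in the plane and, in any dimension, those whose restrictions to lines have only simple inflection points. It yields the strong convergence of gradients in the vanishing viscosity limit for all Lipschitz data, the continuity of $Du$ at every point of differentiability, and a Liouville theorem. A polynomial example shows that the one-dimensional condition, that $H$ be affine on no segment, is no longer sufficient in the plane.
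\end{abstract}

\maketitle

\section{Introduction}
Let $n\geq2$, $H\in C^\infty(\R^n)$, and let $u_0$ be Lipschitz continuous. Whatever the shape of $H$, the solutions of
\begin{equation}\label{hj}
\begin{cases}
\partial_tu_\eps-\eps\Delta u_\eps+H(Du_\eps)=0&\text{ in }\R^n\times(0,\infty),\\
u_\eps(x,0)=u_0(x)&\text{ in }\R^n
\end{cases}
\end{equation}
converge as $\eps\to0$, at the rate $\sqrt\eps$, to the viscosity solution $u$ of the problem with $\eps=0$, see \cite{CL}. Much less is known about their gradients, unless $H$ is convex.

For uniformly convex $H$, solutions are semiconcave. This gives the strong convergence of $Du_\eps$, the continuity of $Du$ on its domain, and compactness and fine regularity properties \cite{ACN,BDR,CS,K,L82}. The optimal rate for $u_\eps-u$ is now also known in this case \cite{CD,CG}. In one space variable convexity can be dropped, because $u_x$ solves a scalar conservation law: by a theorem of L. Tartar \cite{Tartar}, oscillations of $u_x$ do not survive if $H$ is affine on no interval.

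The nonconvex case in several variables is the one for which L.C. Evans \cite{Evans} devised the nonlinear adjoint method. His compensated compactness identities are weighted by an adjoint density, which may concentrate on a null set. F. Camilli, A. Goffi and C. Mendico \cite{CGM} used the method to obtain rates for $Du_\eps-Du$, regularizing effects and Liouville theorems, but their convergence results for gradients rest on semiconcavity. To our knowledge, for Hamiltonians with indefinite Hessian and general Lipschitz data it was not known whether $Du_\eps$ converges strongly, or whether the equation damps the oscillations of $Du$ at all.

Our main result, Theorem \ref{main}, is the estimate
\begin{equation}\label{mainintro}
\|Du_\eps(t)-p\|_{L^\infty(\R^n)}\leq C\left(\frac{\osc_{\R^n}(u_0-p\cdot x)}{t}\right)^{\alpha},\qquad \eps\geq0,\ t>0.
\end{equation}
It holds at every \emph{nondegenerate} slope $p$ (Definition \ref{nondeg}), with $C,\alpha>0$ depending only on $H$, $p$ and the Lipschitz constant of $u_0$. In any dimension, $p$ is nondegenerate if
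\[
|D^2H(p)[\xi,\xi]|+|D^3H(p)[\xi,\xi,\xi]|>0\quad\text{ for all }\xi\neq0.
\]
In the plane, inflections of any finite order are allowed at saddle points. Moreover, if the degenerate slopes form a set of zero length in the plane, then \eqref{mainintro} holds at \emph{every} $p$, with a modulus in place of the power. This is the case for generic $H\in C^\infty(\R^2)$.

For these planar Hamiltonians, and for Hamiltonians without degenerate slopes in any dimension, we deduce:
\begin{itemize}
\item $Du_\eps\to Du$ almost everywhere and in $L^q_{\mathrm{loc}}$, $q<\infty$, for every Lipschitz datum, and the compactness of the gradients of uniformly Lipschitz solutions, see Section \ref{sec;conv};
\item the continuity of $Du$ at each point where $u$ is differentiable, also in Section \ref{sec;conv};
\item a rate for $\|Du_\eps-Du\|_{L^1_{\mathrm{loc}}}$, uniform over Lipschitz data, when no slope is degenerate, see Section \ref{sec;rate};
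\item a Liouville theorem for ancient solutions, see Section \ref{sec;lio}.
\end{itemize}
Strong convergence also holds, in all dimensions, for the double well $H(p)=(|p|^2-1)^2$, which is a model example in \cite{CGM}.

One might expect Tartar's condition to suffice in every dimension. Theorem \ref{counter} shows that it does not. The coercive polynomial
\[
H(p)=(|p|^2-2p_1)^2(|p|^2-2p_2)^2,\qquad p\in\R^2,
\]
is affine on no segment, and yet $H(Du)=0$ has a nonconstant periodic viscosity solution.

Two questions are left open. For $n\geq3$ our condition is open but not generic, and we do not know what happens for a generic $H$. Also, the exponent $\alpha$ produced by the proof is small, and we do not determine the best one.

\section{Preliminary notions and examples}
By a \emph{solution} we mean a continuous viscosity solution of the equation in \eqref{hj}, for some $\eps\geq0$, with bounded spatial gradient. The standard facts that we use are listed as (P1)--(P5) in the Appendix. We write
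\[
H^{(j)}(p;\xi)=\frac{d^j}{ds^j}H(p+s\xi)\Big|_{s=0}.
\]

\begin{defn}\label{nondeg}\hfill
\begin{itemize}
\item[(i)] A slope $p\in\R^n$ has \emph{type at most $k$} if for every $\xi\neq0$ one of the numbers $H^{(j)}(p;\xi)$, $2\leq j\leq k$, is nonzero.
\item[(ii)] It is \emph{nondegenerate} if it has type at most $3$, or if $n=2$, $p$ has finite type and $\det D^2H(p)\neq0$. Otherwise it is \emph{degenerate}.
\item[(iii)] It is \emph{admissible} if it is nondegenerate, or if $n=2$ and the set of degenerate slopes has zero one-dimensional Hausdorff measure.
\end{itemize}
\end{defn}

Nondegenerate slopes form an open set. Type $2$ means that $D^2H(p)$ is definite.

\begin{ex}\label{examples}
All slopes are nondegenerate for $H(p)=f(p_1)+p_2^2+\dots+p_n^2$ whenever $|f''|+|f'''|>0$, and for $H(p)=p_1^2-p_2^2+p_1^4$ in the plane. For $H(p)=(|p|^2-1)^2$ and $|\xi|=1$ we have
\[
H^{(2)}(p;\xi)=4(|p|^2-1)+8(p\cdot\xi)^2,\qquad H^{(3)}(p;\xi)=24\,p\cdot\xi,
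\]
so every $p$ with $|p|\neq1$ is nondegenerate.
\end{ex}

\begin{prop}\label{generic}
Let $H\in C^\infty(\R^2)$. For almost every polynomial $P$ of degree at most $5$, the degenerate slopes of $H+P$ are isolated. In particular, all slopes are admissible for $H+P$.
\end{prop}
\begin{proof}
Put $F=H+P$. For $(p,\xi)$ in the three-dimensional manifold $\R^2\times S^1$, consider
\[
\big(F^{(j)}(p;\xi)\big)_{2\leq j\leq5}\in\R^4,\qquad \big(D^2F(p)\xi,\,F^{(3)}(p;\xi)\big)\in\R^3.
\]
Both maps are submersions in the variable $P$. By the parametric Sard theorem, for almost every $P$ the first has no zeros and the second has a discrete zero set. Thus every slope has finite type. If $p$ is degenerate, then $D^2F(p)$ is singular and $F^{(2)}(p;\xi)=F^{(3)}(p;\xi)=0$ for some $\xi\in S^1$. A singular symmetric $2\times2$ matrix is semidefinite, so $D^2F(p)\xi=0$, and $(p,\xi)$ is a zero of the second map.
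\end{proof}

\begin{lemma}\label{index}
If $p$ has type at most $3$, then $D^2H(p)$ is definite on some hyperplane.
\end{lemma}
\begin{proof}
Let $n_\pm$ be the numbers of positive and negative eigenvalues. The quadratic form vanishes on a subspace of dimension $n-\max\{n_+,n_-\}$. If this dimension were at least $2$, the odd function $H^{(3)}(p;\cdot)$ would vanish at some unit vector of the subspace.
\end{proof}

\section{Two-point estimates for nonconvex Hamilton-Jacobi equations}\label{sec;two}
Let us first recall the known ways of controlling the oscillations of $Du$.
\begin{itemize}
\item[(a)] One-sided bounds on $D^2u$ require convexity or concavity of $H$ \cite{CS,K,L82} or of $u_0$ \cite{BE}. In our setting, kinks of both signs occur.
\item[(b)] For scalar conservation laws one has compensated compactness \cite{Tartar}, the kinetic formulation \cite{LPT} and De Giorgi's method \cite{Silvestre}. These use a large family of entropies, which the system solved by $Du$ lacks in general.
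\item[(c)] The regularizing effect of P.-L. Lions \cite{L85}, obtained by duality in \cite{CGM}, gives \eqref{mainintro} when $H(p)-H(q)-DH(q)\cdot(p-q)\geq c|q-p|^{1/\alpha}$ for all $q$. The left-hand side changes sign if $D^2H(p)$ is indefinite.
\end{itemize}
We estimate $u(x,t)-u(y,t)$ by a concave function of a norm of $x-y$. This device is classical for parabolic equations \cite{AC,IL}, where the diffusion turns concavity into decay. For a first-order equation the maximum principle only preserves such a bound. The aim of this section is to show that the bound improves by a definite amount if one waits long enough.

\subsection{Separation of sub- and supersolutions}
We set $H_p(\pi)=H(p+\pi)-H(p)-DH(p)\cdot\pi$.

\begin{prop}\label{sep}
Let $\mathcal K\subset\R^n\times S^{n-1}$ be a compact set of pairs $(p,e)$ such that $p$ is nondegenerate and, if $n\geq3$, $D^2H(p)$ is definite on $e^\perp$. For every $L'>0$ there is $N\geq1$ with the following property. Let $(p,e)\in\mathcal K$ and $0<\gamma\leq\frac12$. Let $w_1$ be a subsolution and $w_2$ a supersolution of
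\[
\partial_tw+H_p(Dw)=0\quad\text{ in }\R^n\times(-\gamma^{-N},0),
\]
both $L'$-Lipschitz in $(x,t)$. Assume that
\begin{equation}\label{touch}
w_1(x+se+\zeta,t)-w_2(x,t)\leq-\gamma s^2+\gamma^{-1}|\zeta|^2
\end{equation}
for all $t$, all $x,\zeta\in\R^n$ and $|s|\leq1$. Then $w_2(\cdot,0)-w_1(\cdot,0)\geq\gamma^N$.
\end{prop}

The polynomial dependence on $\gamma$ is what will allow us to iterate over infinitely many scales. The next example shows what has to be excluded.

\begin{ex}
For $H(p)=p_1p_2$, the stationary solutions $w_1=\cos x_1-1$ and $w_2=1-\cos x_1$ satisfy \eqref{touch} with $e=(1,0)$ and small $\gamma$. They touch at all times along the line $x_1=0$. This is possible because $H$ is affine in the direction normal to that line.
\end{ex}

We shall prove that a near-contact between $w_1$ and $w_2$ spreads backward in time, first along a line and then along a large flat strip. Testing the equation on the strip will contradict nondegeneracy.

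We begin with a normal form. Write $x=(x_1,y)$ and $\pi=(\sigma,q)$ in $\R\times\R^{n-1}$, and $e_1=(1,0)$. Let $M\geq2$ and $k\geq3$, with $k=3$ if $n\geq3$. Consider a subsolution $w_1$ and a supersolution $w_2$ of $\partial_tw+G(Dw)=0$ under the following assumptions:
\begin{itemize}
\item[(N1)] $G(\pi)=\frac12|q|^2-\frac\mu2\sigma^2+O(|\pi|^3)$ for some $\mu\in\R$, and $|D^jG|\leq M$ on $\R^n$ for $2\leq j\leq k+1$;
\item[(N2)] $|\mu|+|\partial_\sigma^3G(0)|\geq M^{-1}$, and $\max_{2\leq j\leq k}|G^{(j)}(0;\xi)|\geq M^{-1}$ whenever $|\xi|\geq1$;
\item[(N3)] $w_1,w_2$ are $M$-Lipschitz in $(x,t)$, the function $w_1+M|x|^2$ is convex in $x$, and
\[
w_1(x+se_1+\zeta,t)-w_2(x,t)\leq-M^{-1}s^2+M|\zeta|^2\quad\text{ for }|s|\leq1,\ x,\zeta\in\R^n.
\]
\end{itemize}
We put $g=w_2-w_1\geq0$ and $W=\max\{|w_1|,|w_2|\}$.

\begin{prop}\label{normal}
There is $N=N(n,k)$ such that, if \textup{(N1)--(N3)} hold for $-M^N\leq t\leq0$, then $g(\cdot,0)\geq M^{-N}$.
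\end{prop}

\begin{proof}[Proof of Proposition \ref{sep}, assuming Proposition \ref{normal}]
Changing $H$ outside a large ball, we may assume that it has compact support. Let $Q=D^2H(p)$. By compactness there are $c>0$ and $k\geq3$, with $k=3$ if $n\geq3$, such that on $\mathcal K$
\begin{equation}\label{unif}
\max_{2\leq j\leq k}|H^{(j)}(p;\xi)|\geq c,\qquad |Q\xi|+|H^{(3)}(p;\xi)|\geq c\qquad\text{ for }|\xi|=1.
\end{equation}

Suppose first that $n=2$. The cubic form vanishes in some direction, so $|Q|\geq c$. Let $e'\perp e$ be a unit vector. For one of the values $r\in\{0,\pm\gamma/2\}$ we have $|Q(e'-re)\cdot(e'-re)|\geq c'\gamma^2$. We replace $e$ by $e+re'$, and \eqref{touch} remains true with $\gamma/2$ in place of $\gamma$.

In all dimensions, $Q$ is now definite on $e^\perp$, with constant at least $c'\gamma^2$. We may assume it is positive there, after replacing $(w_1,w_2,H_p)$ by $(-w_2,-w_1,-H_p(-\,\cdot))$ if necessary. Next we replace $w_1$ by $\sup_\zeta\{w_1(x+\zeta,t)-4\gamma^{-1}|\zeta|^2\}$. This is a larger, semiconvex, $L'$-Lipschitz subsolution, and it satisfies \eqref{touch} with $\gamma/4$.

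Finally, let $f_2,\dots,f_n$ be a $Q$-orthonormal basis of $e^\perp$. Let $f_1$ be the vector with $f_1\cdot e=1$ which is $Q$-orthogonal to $e^\perp$. Then $Qf_1=-\mu e$, where $\mu=-Qf_1\cdot f_1$. In the coordinates $(f_i\cdot x)_i$ the vector $e$ becomes $e_1$, and the Hamiltonian becomes $G(\pi)=H_p(\sum_i\pi_if_i)$. The change of variables and its inverse are bounded by powers of $\gamma^{-1}$. By \eqref{unif}, conditions (N1)--(N3) hold with $M$ equal to a fixed power of $\gamma^{-1}$.
\end{proof}

The rest of this subsection is devoted to Proposition \ref{normal}. In it, $C$ denotes positive numbers bounded by $M^{N}$ for some $N=N(n,k)$. All time intervals are understood to lie in the domain of $w_1,w_2$. We first show that a near-contact persists backward in time.

\begin{lemma}\label{line}
If $g(x_0,t_0)\leq d\leq1$ and $T\geq1$, then
\[
|w_i(x_0,t)-w_1(x_0,t_0)|\leq CT^2\sqrt d\qquad\text{ for }t_0-T\leq t\leq t_0,\ i=1,2.
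\]
\end{lemma}
\begin{proof}
Let $(x_0,t_0)=(0,0)$ and $\sqrt\nu=(12M^{3/2}T)^{-1}$. Define the Lipschitz function
\[
m(t)=\min_{x,x'}\big\{w_2(x',t)-w_1(x,t)+2M|x-x'|^2+\nu|x'|^2\big\}.
\]
By (N3), a minimum point satisfies $M|x-x'|^2+\nu|x'|^2\leq m(t)$. Hence, with $\pi=4M(x-x')$,
\[
|G(\pi)-G(\pi-2\nu x')|\leq M\big(4\sqrt{Mm}+2\sqrt{\nu m}\big)\,2\sqrt{\nu m}\leq m/T.
\]
By (P4) we get $m'\geq-m/T$ in the viscosity sense. Since $m(0)\leq d$, we have $m\leq3d$ on $[-T,0]$. The minimum points are therefore within $CT\sqrt d$ of the origin, and $g(0,t)\leq d_1:=CT\sqrt d$ on $[-T,0]$.

Now let $m_1(t)=\max_x\{w_1-2M|x|^2\}$ and $m_2(t)=\min_x\{w_2+2M|x|^2\}$. By (N3), both lie in $[w_1(0,t),w_2(0,t)]$, and their extremal points satisfy $M|x|^2\leq d_1$. Since $|G(\pi)|\leq M|\pi|^2$, the equation gives $m_1'\leq Cd_1$ and $m_2'\geq-Cd_1$. For $t\in[-T,0]$ it follows that
\[
w_2(0,t)\geq m_1(t)\geq w_1(0,0)-CTd_1,\qquad w_1(0,t)\leq m_2(t)\leq w_2(0,0)+CTd_1.
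\]
Together with $0\leq g(0,t)\leq d_1$, this proves the lemma.
\end{proof}

We now fix
\[
\delta=M^{-N_0},\qquad\rho=\delta^4,\qquad\ell=\delta^{-k-1},
\]
where $N_0=N_0(n,k)$ is so large that $C\delta^{1/6}\leq1$ for each of the finitely many constants $C$ below. None of these constants depends on $N_0$.

\begin{defn}
Let $\chi:\R^{n-1}\to\R$ be linear with $|D\chi|\leq M$, let $O\subset\R^{n-1}$ be bounded, open and convex, and let $I$ be a compact interval. The triple $(\chi,O,I)$ is a \emph{sheet} if $W(\chi(y),y,t)\leq\delta^2$ on $\overline O\times I$. On a sheet we define, for $|\sigma|\leq\delta$,
\[
R^\sigma(y,t)=\max_{|x_1-\chi(y)|\leq1}\{w_1(x_1,y,t)-\sigma x_1\},\qquad
V^\sigma(y,t)=\min_{|x_1-\chi(y)|\leq1}\{w_2(x_1,y,t)-\sigma x_1\}.
\]
\end{defn}

These partial Legendre transforms freeze the variable $\sigma$. In the remaining variables, $G$ is convex near the origin.

\begin{lemma}\label{ridge}
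On a sheet, the following hold for $|\sigma|\leq\delta$.
\begin{itemize}
\item[(i)] The extremal points satisfy $|x_1-\chi(y)|\leq C\delta$. Moreover $|R^\sigma+\sigma\chi|\leq1$, $|V^\sigma+\sigma\chi|\leq1$, and $R^\sigma\leq V^\sigma+M\sigma^2$.
\item[(ii)] In the interior of $O\times I$, $R^\sigma$ is a Lipschitz subsolution and $V^\sigma$ a Lipschitz supersolution of $\partial_tU+G(\sigma,D_yU)=0$. The spatial part $q$ of any supergradient of $R^\sigma$ satisfies $|q|\leq\delta^{1/3}$.
\end{itemize}
Assume in addition that $\sigma>0$ and $\mu=\lambda^2$ with $\lambda>0$.
\begin{itemize}
\item[(iii)] If $y,y'\in\overline O$, $\tau=|y-y'|/(\lambda\sigma)$ and $t,t+\tau\in I$, then
\[
R^\sigma(y',t+\tau)-R^\sigma(y,t)\leq\lambda\sigma|y-y'|+C\sigma^3\tau.
\]
\item[(iv)] If $y_0\in O$, $\bar\tau>0$ and $[t-\bar\tau,t]\subset I$, there are $y\in\overline O$ and $\tau\in(0,\bar\tau]$, with $y\in\partial O$ or $\tau=\bar\tau$, such that
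\[
V^\sigma(y_0,t)-V^\sigma(y,t-\tau)\geq\lambda\sigma|y-y_0|+\sigma^{3/2}\big||y-y_0|-\lambda\sigma\tau\big|-C\sigma^3\tau.
\]
\end{itemize}
\end{lemma}
\begin{proof}
(i) Put $s=x_1-\chi(y)$. By (N3), $w_1\leq\delta^2-s^2/M$ and $w_2\geq-\delta^2+s^2/M$ for $|s|\leq1$. Comparing with $s=0$, an extremal point satisfies $s^2/M\leq2\delta^2+\delta|s|$. Hence $|s|\leq C\delta$, and $R^\sigma+\sigma\chi$, $V^\sigma+\sigma\chi$ are bounded by $C\delta^2$. The maximum and minimum points are at distance at most $1$, so (N3) gives $R^\sigma-V^\sigma\leq\max_s(-s^2/M-\sigma s)\leq M\sigma^2$.

(ii) The extremal points are interior. Thus, if $R^\sigma-\varphi$ has a local maximum at $(y,t)$, then $w_1-\sigma x_1-\varphi$ has one at the corresponding point $(x,t)$, and similarly for $V^\sigma$. This gives the two viscosity inequalities. At that point $g\leq C\delta$ by (i), and $\pi=(\sigma,D\varphi)$ is the gradient of the semiconvex function $w_1(\cdot,t)$. By (N3),
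\[
w_1(x,t)+\pi\cdot\zeta-M|\zeta|^2\leq w_1(x+\zeta,t)\leq w_2(x,t)+M|\zeta|^2\quad\text{ for all }\zeta.
\]
Therefore $|\pi|^2\leq8Mg(x,t)\leq C\delta\leq\delta^{2/3}$.

(iii) By (N1),
\begin{equation}\label{taylor}
\Big|G(\sigma,q)-\tfrac12|q|^2+\tfrac12\lambda^2\sigma^2\Big|\leq4M(\sigma^3+|q|^3).
\end{equation}
Let $c=(y'-y)/\tau$, so that $|c|=\lambda\sigma$, and let $|q|\leq\delta^{1/3}$. The quantity $c\cdot q-\frac12|q|^2+4M|q|^3$ is nonpositive if $|q|\geq4|c|$, and is at most $\frac12|c|^2+C\sigma^3$ otherwise. By (ii), $\partial_tR^\sigma+c\cdot DR^\sigma\leq\lambda^2\sigma^2+C\sigma^3$ almost everywhere. Since $R^\sigma$ is Lipschitz and $O$ is convex, this can be integrated along the segment.

(iv) By \eqref{taylor}, $V^\sigma$ is a supersolution for the convex Hamiltonian
\[
\overline G(q)=\tfrac12|q|^2+4M|q|^3-\tfrac12\lambda^2\sigma^2+4M\sigma^3.
\]
In the definition of the conjugate $\overline G^{\,*}(c)$, take $q$ equal to $\lambda\sigma\pm\sigma^{3/2}$ times a unit vector in the direction of $c$. This gives
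\[
\overline G^{\,*}(c)\geq\lambda\sigma|c|+\sigma^{3/2}\big||c|-\lambda\sigma\big|-C\sigma^3,
\]
and the claim follows from (P5).
\end{proof}

Properties (iii) and (iv) are nearly opposite inequalities. The next lemma uses this to produce new near-contacts at known positions. From now on, $K$ denotes numbers bounded by $\delta^{-N}$ for some $N=N(n,k)$, \emph{independently of $\sigma$}. We also set $\tau_\sigma=4\ell/(\lambda\sigma)$.

\begin{lemma}\label{spread}
Let $\mu=\lambda^2$ with $\lambda\geq\delta$, and let $0<\sigma\leq\delta/2$. Let $(\chi,O,I)$ be a sheet with $0\in O\subset B_{2\ell}$, and let $y_0\in O$ satisfy $\chi(y_0)=\lambda|y_0|$. Assume that
\[
W(0,0,\cdot)\leq\sigma^2\quad\text{ and }\quad W(\lambda|y_0|,y_0,\cdot)\leq\sigma^2\qquad\text{ on }I.
\]
Let $0<\bar\tau\leq\tau_\sigma$ and $[t-\bar\tau,t+\tau_\sigma]\subset I$. Then there are $y\in\overline O$ and $\tau\in(0,\bar\tau]$, with $y\in\partial O$ or $\tau=\bar\tau$, such that
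\begin{gather}
|y_0|+|y-y_0|-|y|\leq K\sigma,\qquad\big||y-y_0|-\lambda\sigma\tau\big|\leq K\sqrt\sigma,\label{position}\\
W(\lambda|y|,y,t-\tau)\leq K\sigma.\label{value}
\end{gather}
\end{lemma}
\begin{proof}
Take $y,\tau$ from Lemma \ref{ridge}-(iv) and put $t'=t-\tau$. Let $\sigma'\in[\sigma/2,2\sigma]$. Then $|y|/(\lambda\sigma')\leq\tau_\sigma$ and $R^{\sigma'}(0,\cdot)\geq-\sigma^2$. Lemma \ref{ridge}-(iii) with $y'=0$ gives
\begin{equation}\label{lower}
R^{\sigma'}(y,t')+\lambda\sigma'|y|\geq-K\sigma^2.
\end{equation}
By Lemma \ref{ridge}-(i), the number $E=V^\sigma(y,t')+\lambda\sigma|y|$ is also at least $-K\sigma^2$. On the other hand $V^\sigma(y_0,t)\leq\sigma^2-\lambda\sigma|y_0|$, so Lemma \ref{ridge}-(iv) yields
\[
E+\lambda\sigma\big(|y_0|+|y-y_0|-|y|\big)+\sigma^{3/2}\big||y-y_0|-\lambda\sigma\tau\big|\leq K\sigma^2.
\]
This proves \eqref{position} and $|E|\leq K\sigma^2$.

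Let $x_1^+$ and $x_1^-$ be extremal points for $R^\sigma(y,t')$ and $V^\sigma(y,t')$. Consider the affine function
\[
A(\sigma')=w_2(x_1^-,y,t')-\sigma'(x_1^--\lambda|y|).
\]
We have $A(\sigma)=E$. As in Lemma \ref{ridge}-(i), condition (N3) gives $R^{\sigma'}(y,t')+\lambda\sigma'|y|\leq A(\sigma')+M\sigma'^2$. By \eqref{lower}, both $A(\sigma/2)$ and $A(2\sigma)$ are at least $-K\sigma^2$. Consequently
\[
\big|x_1^--\lambda|y|\big|\leq K\sigma,\qquad|w_2(x_1^-,y,t')|\leq K\sigma^2.
\]
Finally, let $s=x_1^+-x_1^-$. By \eqref{lower}, the bound on $E$ and (N3),
\[
-K\sigma^2\leq(R^\sigma-V^\sigma)(y,t')=w_1(x_1^+,y,t')-w_2(x_1^-,y,t')-\sigma s\leq-s^2/M-\sigma s.
\]
Hence $|s|\leq K\sigma$ and $|w_1(x_1^+,y,t')|\leq K\sigma^2$. The Lipschitz bound now gives \eqref{value}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{normal}]
Suppose that the conclusion fails. After a translation and the addition of a constant, $w_1(0,0)=0$ and $g(0,0)<M^{-N}$. Given any $N'$, Lemma \ref{line} shows that, for $N$ large in terms of $N'$,
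\begin{equation}\label{axis}
W(0,0,t)\leq\delta^{N'}\quad\text{ for }t\in I_*:=[-\delta^{-N'},0].
\end{equation}
We derive a contradiction for a large $N'=N'(n,k)$. Note that $(0,B_\rho,I_*)$ is a sheet.

We shall use twice the following inequality. If $|\sigma|+|q_0|\leq C\delta$, $q'\perp q_0$ and $|q'|\leq\delta^{1/3}$, then (N1) gives
\begin{equation}\label{transv}
G(\sigma,q_0+q')-G(\sigma,q_0)\geq\tfrac12|q'|^2-C|q'|(\delta^2+|q'|^2)\geq-C\delta^4.
\end{equation}

\emph{Step 1: $\mu\geq\delta^2$.} On the sheet $(0,B_\rho,I_*)$, Lemma \ref{ridge}-(ii) and \eqref{transv} give $\partial_tR^\sigma\leq-G(\sigma,0)+C\delta^4$ almost everywhere. Since $|R^\sigma|\leq1$ and $|I_*|\geq\delta^{-4}$, we get $G(\pm\delta,0)\leq C\delta^4$. By Taylor's formula,
\[
\mu\geq\tfrac13|\partial_\sigma^3G(0)|\,\delta-C\delta^2.
\]
If $\mu<\delta^2$, this implies $|\mu|+|\partial^3_\sigma G(0)|\leq C\delta$, against (N2). Thus $\lambda:=\sqrt\mu\in[\delta,M]$.

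We now choose the parameters, in this order:
\[
\sigma_1=\delta^{N_1},\qquad J=\lceil2\ell/\rho\rceil,\qquad T_1=(2J+1)\tau_{\sigma_1},\qquad\sigma_0=\delta^{N_2},\qquad N'.
\]
We take $N_1$ so large that $K\sqrt{\sigma_1}<\rho/2$, and then $N_2$ so large that $KT_1^2\sqrt{\sigma_0}\leq\sigma_1^2$, for all the constants $K$ in Steps 2 and 3. Finally we take $N'$ so large that $\delta^{N'}\leq\sigma_0^2$ and $\delta^{-N'}\geq2\tau_{\sigma_0}+T_1$. Since $\lambda\geq\delta$, these exponents can be chosen depending only on $n$ and $k$.

\emph{Step 2: a second line of near-contact.} Apply Lemma \ref{spread} on $(0,B_\rho,I_*)$ with
\[
\sigma=\sigma_0,\qquad y_0=0,\qquad t=-\tau_{\sigma_0},\qquad\bar\tau=2\rho/(\lambda\sigma_0).
\]
The second inequality in \eqref{position} excludes $\tau=\bar\tau$. Hence $y=\rho\omega$ for a unit vector $\omega\in\R^{n-1}$. Put $v=(\lambda,\omega)\in\R^n$. By \eqref{value}, $W(\rho v,t_1)\leq K\sigma_0$ at some time $t_1\in[-2\tau_{\sigma_0},0]$. Lemma \ref{line} then gives
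\begin{equation}\label{second}
W(\rho v,t)\leq KT_1^2\sqrt{\sigma_0}\leq\sigma_1^2\quad\text{ for }t_1-T_1\leq t\leq t_1.
\end{equation}

\emph{Step 3: a strip of near-contact.} For $0\leq j\leq J$ let
\[
r_j=\rho+j\rho/2,\qquad I_j=[t_1-T_1,\,t_1-2j\tau_{\sigma_1}].
\]
Let $O_j\subset B_{2\ell}$ be the open $\rho$-neighbourhood of the segment $[0,r_j\omega]$, and let $\chi(y)=\lambda\,\omega\cdot y$. We claim that
\begin{equation}\label{strip}
W(rv,t)\leq\delta^3\quad\text{ for }0\leq r\leq r_j,\ t\in I_j.
\end{equation}
Since $\delta^3+C\rho\leq\delta^2$, this implies that $(\chi,O_j,I_j)$ is a sheet.

For $j=0$ the claim follows from \eqref{axis} and the Lipschitz bound. Assume it for some $j<J$, and let $\rho<r\leq r_{j+1}$ and $t'\in I_{j+1}$. By \eqref{axis} and \eqref{second}, Lemma \ref{spread} applies on $(\chi,O_j,I_j)$ with
\[
\sigma=\sigma_1,\qquad y_0=\rho\omega,\qquad\bar\tau=(r-\rho)/(\lambda\sigma_1),\qquad t=t'+\bar\tau.
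\]
Let $y,\tau$ be given by the lemma, and put $z=y-y_0$. By \eqref{position},
\[
\big|z-|z|\omega\big|^2=\frac{|z|}\rho\Big((\rho+|z|)^2-|y|^2\Big)\leq K\sigma_1,\qquad\big||z|-\lambda\sigma_1\tau\big|\leq K\sqrt{\sigma_1}.
\]
Therefore $|y-(\rho+\lambda\sigma_1\tau)\omega|\leq K\sqrt{\sigma_1}<\rho/2$. Since $\rho+\lambda\sigma_1\tau\leq r\leq r_j+\rho/2$, the point $y$ lies in the open set $O_j$. This forces $\tau=\bar\tau$, and so $|y-r\omega|\leq K\sqrt{\sigma_1}$. By \eqref{value}, $W(rv,t')\leq K\sqrt{\sigma_1}\leq\delta^3$.

Each step starts again from \eqref{axis} and \eqref{second}, and uses the previous step only to know that $(\chi,O_j,I_j)$ is a sheet. The constants $K$ are thus independent of $j$, and \eqref{strip} is proved.

\emph{Step 4: conclusion.} We have $r_J\geq\ell$ and $|I_J|\geq\ell$. Let $t_2$ be the midpoint of $I_J$, and write $y^\perp=y-(\omega\cdot y)\omega$. On the set
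\[
\{0\leq\omega\cdot y\leq\ell,\ |y^\perp|\leq\rho,\ |t-t_2|\leq\ell/2\}\subset\overline{O_J}\times I_J
\]
consider the function
\[
\varphi(y,t)=\frac{16}{\ell^2}\Big(\big(\omega\cdot y-\tfrac\ell2\big)^2+(t-t_2)^2\Big)+\frac{4|y^\perp|^2}{\rho^2}.
\]
It vanishes at the centre and is at least $4$ on the boundary. Let $|\sigma|\leq\delta$. By Lemma \ref{ridge}-(i), the function $R^\sigma+\sigma\chi-\varphi$ has an interior maximum. By Lemma \ref{ridge}-(ii), there is $q$ with
\begin{equation}\label{test}
|q|\leq\delta^{1/3},\qquad|q\cdot\omega+\lambda\sigma|\leq16/\ell,\qquad G(\sigma,q)\leq16/\ell.
\end{equation}
Put $\xi=(1,-\lambda\omega)$, and note that $G^{(2)}(0;\xi)=0$.

Suppose that $n\geq3$, so that $k=3$. By \eqref{test} and \eqref{transv} with $q_0=-\lambda\sigma\omega$, we have $G(\pm\delta\xi)\leq C\delta^4$. Taylor's formula gives $|G^{(3)}(0;\xi)|\leq C\delta$, against (N2).

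Suppose that $n=2$. Then $q$ is parallel to $\omega$, and \eqref{test} gives $G(\sigma\xi)\leq C/\ell$. An interior minimum of $V^\sigma+\sigma\chi+\varphi$ gives in the same way $G(\sigma\xi)\geq-C/\ell$. Thus the Taylor polynomial of degree $k$ of $\sigma\mapsto G(\sigma\xi)$ is bounded by $C\delta^{k+1}$ on $[-\delta,\delta]$. All its coefficients are then bounded by $C\delta$, which again contradicts (N2).
\end{proof}

\subsection{Improvement of two-point bounds}
For $n\geq3$, Proposition \ref{sep} applies only to certain directions $e$. We therefore measure $x-y$ in a norm which, near each point, is affine along one of these directions. Given a unit vector $\bar e$ and $\theta\in[0,1)$, let
\[
\mathcal E=\{e\in S^{n-1}:|e\cdot\bar e|\geq\theta\},\qquad
h(z)=\begin{cases}|z|-\theta|z\cdot\bar e|&\text{ if }|z\cdot\bar e|\geq\theta|z|,\\ \sqrt{1-\theta^2}\,|z^\perp|&\text{ otherwise},\end{cases}
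\]
where now $z^\perp=z-(z\cdot\bar e)\bar e$. This is the support function of the lens $\overline B_1(\theta\bar e)\cap\overline B_1(-\theta\bar e)$. It satisfies $(1-\theta)|z|\leq h(z)\leq|z|$, and $Dh$ is Lipschitz on the unit sphere. Hence
\begin{equation}\label{C11}
h(z+\zeta)\leq h(z)+Dh(z)\cdot\zeta+C_\theta|\zeta|^2\qquad\text{ for }|z|\geq1,\ \zeta\in\R^n.
\end{equation}
Moreover, for each $z\neq0$ there is $e\in\mathcal E$ such that
\begin{equation}\label{flat}
Dh(z+se)=Dh(z)\ \text{ for }|s|\leq|z|/4,\qquad 1-\theta\leq Dh(z)\cdot e\leq1.
\end{equation}
Indeed, if $z/|z|\in\mathcal E$ we take $e=z/|z|$. Otherwise $z=a_+e_++a_-e_-$, where $e_\pm=\sqrt{1-\theta^2}\,z^\perp/|z^\perp|\pm\theta\bar e$, $a_\pm\geq0$ and $a_++a_-\geq|z|$. The gradient $Dh$ is constant on the cone generated by $e_\pm$, and we take the vector with the larger coefficient.

Fix $L\geq1$ and $p_0$ with $|p_0|\leq L$. We write $f\in\mathcal C(a,\eta)$ if
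\[
f(x)-f(y)\leq a+p_0\cdot(x-y)+\eta\,h(x-y)\qquad\text{ for all }x,y\in\R^n.
\]
By (P1) and translation invariance, any bound on $u_\eps(x,t)-u_\eps(y,t)$ by a function of $x-y$ persists at later times.

\begin{lemma}\label{step}
Let $\mathcal P$ be a compact set of nondegenerate slopes. If $n\geq3$, assume that $D^2H(p)$ is definite on $e^\perp$ for all $(p,e)\in\mathcal P\times\mathcal E$. Then there is $N_*\geq1$, depending only on $H,L,\mathcal P,\mathcal E$, with the following property. Let $a,\eta>0$ and $0<\kappa\leq\frac12$ satisfy $\eta+\kappa\leq1$ and
\begin{equation}\label{shell}
p_0+\eta'Dh(z)\in\mathcal P\qquad\text{ for all }\eta'\in[\eta,\eta+\kappa],\ z\neq0.
\end{equation}
If $u_0\in\mathcal C(a,\eta)$ is $L$-Lipschitz, then $u_\eps(\cdot,t)\in\mathcal C(a/2,\eta+\kappa)$ for all $\eps\geq0$ and $t\geq a\kappa^{-N_*}$.
\end{lemma}
\begin{proof}
The function $u_\eps(rx,rt)/r$ is a solution with viscosity $\eps/r$, so we may assume $a=64L$. Put $b=\kappa^2/(8a)$ and $r_*=4a/\kappa$. Define a concave function $\phi$ by $\phi(0)=0$ and $\phi'(r)=\max\{\eta,\eta+\kappa-2br\}$. It is quadratic on $[0,r_*]$, and
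\[
\eta r\leq\phi(r)\leq(\eta+\kappa)r\ \text{ for }r\geq0,\qquad\phi(r)\geq\eta r+\tfrac32a\ \text{ for }r\geq r_*/2.
\]
Set
\[
\Phi(z)=p_0\cdot z+\phi(h(z)),\qquad\Theta(t)=\sup_{x,y}\{u_\eps(x,t)-u_\eps(y,t)-\Phi(x-y)\}.
\]
Then $\Theta$ is nonincreasing and $\Theta\leq a$. It suffices to bound the time at which $\Theta$ reaches $a/2$.

\emph{Step 1: concavity at the relevant points.} Suppose that $z=x-y$ and
\begin{equation}\label{relevant}
u_\eps(x,t)-u_\eps(y,t)-\Phi(z)\geq a/4.
\end{equation}
The Lipschitz bound gives $|z|\geq8$, and $u_\eps(\cdot,t)\in\mathcal C(a,\eta)$ gives $h(z)\leq r_*/2$. Let $p=D\Phi(z)$, which lies in $\mathcal P$ by \eqref{shell}. Take $e$ as in \eqref{flat} and put $h_e=Dh(z)\cdot e$. For $|s|\leq1$,
\[
\Phi(z+se)=\Phi(z)+s\,p\cdot e-bh_e^2s^2,\qquad|D\Phi(z+se)-p|\leq2bh_e|s|.
\]
By \eqref{C11}, the concavity of $\phi$ and Young's inequality, we obtain
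\begin{equation}\label{barrier}
\Phi(z+se+\zeta)\leq\Phi(z)+p\cdot(se+\zeta)-\gamma s^2+\gamma^{-1}|\zeta|^2\qquad\text{ for }|s|\leq1,\ \zeta\in\R^n.
\end{equation}
Here $\gamma=c_0\kappa^2$, and $c_0=c_0(n,\theta,L)>0$ is small. Let $N$ be given by Proposition \ref{sep} for $\mathcal K=\mathcal P\times\mathcal E$ and a suitable $L'=L'(H,L,\mathcal P)$. Put $T=\gamma^{-N}$ and $\eps_1=\gamma^{3N+1}$.

\emph{Step 2: the case $\eps\leq\eps_1$.} Let first $\eps=0$, and shift time so that a given interval of length $T$ becomes $[-T,0]$. Let $(x,y)$ satisfy \eqref{relevant} at time $0$, with $z,p,e$ as in Step 1. Writing $X=x'+tDH(p)$, define
\begin{align*}
w_2(x',t)&=u(X,t)-p\cdot X+tH(p),\\
w_1(x',t)&=u(X+z,t)-p\cdot X+tH(p)-\Phi(z)-\Theta(-T).
\end{align*}
Both functions solve $\partial_tw+H_p(Dw)=0$. By \eqref{barrier} and the monotonicity of $\Theta$, they satisfy \eqref{touch}. Proposition \ref{sep} at $x'=y$ gives $u(x,0)-u(y,0)-\Phi(z)\leq\Theta(-T)-\gamma^N$. Returning to the original time, we have shown that
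\[
\Theta(t+T)\leq\max\{a/4,\ \Theta(t)-\gamma^N\}.
\]
If $0<\eps\leq\eps_1$, we compare $u_\eps$ on $[t,t+T]$ with the inviscid solution starting from $u_\eps(\cdot,t)$. By (P2) they differ by at most $C_nL\sqrt{\eps_1T}\leq\gamma^N/4$, provided $c_0$ is small. Hence, for all $\eps\leq\eps_1$,
\[
\Theta(t+T)\leq\max\{a/2,\ \Theta(t)-\gamma^N/2\}.
\]
It follows that $\Theta(t)\leq a/2$ for $t\geq2a\gamma^{-2N}$.

\emph{Step 3: the case $\eps>\eps_1$.} Here the classical parabolic argument suffices. Let $t_*=a/(2\eps_1\gamma)$, and suppose that $\Theta(t_*)>a/2$. For small $\nu>0$, the function
\[
u_\eps(x,t)-u_\eps(y,t)-\Phi(x-y)-(a-\eps_1\gamma t)-\nu\sqrt{1+|y|^2}
\]
has a positive supremum over $\R^{2n}\times[0,t_*]$. Where it is positive, \eqref{relevant} holds and $x,y$ stay in a bounded set. The supremum is thus attained, at a time $t>0$. There $Du_\eps(x)=p$ and $|Du_\eps(y)-p|\leq\nu$.

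We vary $x$ and $y$ separately in the direction $e$, using \eqref{barrier}, and jointly in the directions orthogonal to $e$. This gives $\Delta u_\eps(x)-\Delta u_\eps(y)\leq-4\gamma+n\nu$. The equation then yields
\[
0\leq\partial_tu_\eps(x)-\partial_tu_\eps(y)+\eps_1\gamma\leq\eps(-4\gamma+n\nu)+C\nu+\eps_1\gamma,
\]
which is false for small $\nu$. Therefore $\Theta(t_*)\leq a/2$.

In both cases the time needed is at most $a\kappa^{-N_*}$ for a suitable $N_*$, since $\gamma=c_0\kappa^2$ and $\kappa\leq\frac12$.
\end{proof}

\section{Quantitative properties of the gradient}

\subsection{The regularizing effect}
We can now prove the main result.

\begin{thm}\label{main}
Let $L\geq1$, and let $p_0$ be an admissible slope with $|p_0|\leq L$. There is a nondecreasing function $\varpi$ with $\varpi(0+)=0$, depending only on $H,L,p_0$, such that
\[
\|Du_\eps(t)-p_0\|_{L^\infty(\R^n)}\leq\varpi\left(\frac{\osc_{\R^n}(u_0-p_0\cdot x)}t\right)
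\]
for all $L$-Lipschitz data $u_0$, all $\eps\geq0$ and all $t>0$. If $p_0$ ranges over a compact set of nondegenerate slopes, one can take $\varpi(s)=Cs^\alpha$, with $C,\alpha>0$ depending only on $H$, $L$ and that set.
\end{thm}
\begin{proof}
Let $a=\osc(u_0-p_0\cdot x)$. We may assume $0<a<\infty$, and then $u_0\in\mathcal C(a,\eta)$ for all $\eta>0$. Suppose that $\mathcal P,\mathcal E,\eta,\kappa$ satisfy the hypotheses of Lemma \ref{step}. Put
\[
\vartheta=2^{-1/(2N_*)},\qquad\kappa_j=\kappa(1-\vartheta)\vartheta^j,\qquad a_j=2^{-j}a,\qquad\eta_j=\eta+\sum_{i<j}\kappa_i.
\]
By the lemma, the solution passes from $\mathcal C(a_j,\eta_j)$ to $\mathcal C(a_{j+1},\eta_{j+1})$ within time $a_j\kappa_j^{-N_*}$. These times have a finite sum,
\[
\sum_{j\geq0}a_j\kappa_j^{-N_*}=a\kappa^{-N_*}(1-\vartheta)^{-N_*}\sum_{j\geq0}2^{-j/2}=:C_1a\kappa^{-N_*}.
\]
After this time the solution lies in $\mathcal C(a_j,\eta+\kappa)$ for every $j$. Since $h(z)\leq|z|$, we conclude that
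\begin{equation}\label{iter}
\|Du_\eps(t)-p_0\|_{L^\infty(\R^n)}\leq\eta+\kappa\qquad\text{ for }t\geq C_1a\kappa^{-N_*}.
\end{equation}

Let $\bar p$ be nondegenerate, and let $\mathcal P=\overline B_{3r}(\bar p)$, $r\leq\frac12$, consist of nondegenerate slopes. If $n=2$ we take $\theta=0$. If $n\geq3$, Lemma \ref{index} provides $\bar e$ such that $D^2H(\bar p)$ is definite on $\bar e^\perp$. For $r$ small and $\theta$ close to $1$, definiteness then holds on all of $\mathcal P\times\mathcal E$. Thus \eqref{iter} applies to every $p_0\in B_r(\bar p)$ with $\eta=\kappa\leq r$.

We choose $\kappa=(C_1a/t)^{1/N_*}$ if this number is at most $r$, and use the bound $|Du_\eps-p_0|\leq2L$ otherwise. This gives the estimate with $\varpi(s)=Cs^{1/N_*}$. Uniformity on compact sets follows by a finite covering.

Finally, let $n=2$ and let the closed set $\mathcal D$ of degenerate slopes have zero length. Then $\{|p-p_0|:p\in\mathcal D\}$ is a closed null subset of $\R$. Hence there are arbitrarily small $\eta,\kappa>0$ such that the annulus $\mathcal P=\{\eta\leq|p-p_0|\leq\eta+\kappa\}$ does not meet $\mathcal D$. Estimate \eqref{iter} with $\theta=0$ shows that $\|Du_\eps(t)-p_0\|_\infty\to0$ as $a/t\to0$, uniformly in $u_0$ and $\eps$.
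\end{proof}

We also need a local version.

\begin{cor}\label{local}
Let $p_0,L,\varpi$ be as in Theorem \ref{main}. There are $\Lambda,C\geq1$, depending only on $H$ and $L$, with the following property. Let $u_\eps$ be a solution on $\R^n\times[t-r,t]$ with $|Du_\eps|\leq L$ and $0\leq\eps\leq r$. Then
\[
\|Du_\eps(t)-p_0\|_{L^\infty(B_r(x_0))}\leq\varpi\Big(\frac1r\osc_{B_{\Lambda r}(x_0)}\big(u_\eps(x,t-r)-p_0\cdot x\big)\Big)+Ce^{-r/(2\eps)},
\]
where the last term is absent if $\eps=0$.
\end{cor}
\begin{proof}
By scaling, let $x_0=0$ and $r=t=1$. Put $c=\max_{\overline B_L}|DH|$ and $\Lambda=\sqrt n\,(c+4)$. Truncate $u_\eps(x,0)-p_0\cdot x$ between its infimum and supremum on $B_\Lambda$, and add $p_0\cdot x$ back. The result is $L$-Lipschitz, and Theorem \ref{main} applies to the solution $\tilde u_\eps$ with this datum.

Let $w=u_\eps-\tilde u_\eps$. If $\eps=0$, then $w(\cdot,1)=0$ on $B_2$ by finite speed of propagation. If $\eps>0$, then $|\partial_tw-\eps\Delta w|\leq c|Dw|$. The function
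\[
Z=2L\eps\sum_{i,\pm}\exp\frac{\pm x_i-(c+4)+(c+1)t}\eps
\]
satisfies $\partial_tZ-\eps\Delta Z\geq c|DZ|$, and $Z\geq|w|$ at $t=0$. By the maximum principle, $|w(\cdot,1)|\leq4nL\eps e^{-1/\eps}$ on $B_2$. By (P3), $|D^2w(\cdot,1)|\leq C/\eps$. Interpolation gives $|Dw(\cdot,1)|\leq Ce^{-1/(2\eps)}$ on $B_1$.
\end{proof}

\subsection{Convergence of gradients in the vanishing viscosity limit}\label{sec;conv}
In the next statement the initial data may vary with $j$, and their gradients may oscillate.

\begin{thm}\label{conv}
Let $u_j$ be solutions on $\R^n\times(0,\infty)$ with viscosities $\eps_j\geq0$, $\eps_j\to0$, and $|Du_j|\leq L$. Assume that $u_j\to u$ locally uniformly. If $u$ is differentiable at $(x_0,t_0)$ and $p_0=Du(x_0,t_0)$ is admissible, then
\begin{equation}\label{pointwise}
\lim_{r\to0}\limsup_{j\to\infty}\|Du_j-p_0\|_{L^\infty(B_r(x_0)\times(t_0-r,t_0+r))}=0.
\end{equation}
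In particular, if all slopes in $\overline B_L$ are admissible, then:
\begin{itemize}
\item[(i)] $Du_j\to Du$ almost everywhere and in $L^q_{\mathrm{loc}}$ for every $q<\infty$;
\item[(ii)] the gradients of the inviscid solutions with $|Du|\leq L$ form a compact subset of $L^q_{\mathrm{loc}}$, $q<\infty$;
\item[(iii)] the differential of such a solution is continuous on the set where it exists.
\end{itemize}
\end{thm}
\begin{proof}
By differentiability and locally uniform convergence,
\[
\limsup_{j\to\infty}\ \sup_{|t-t_0|<r}\ \osc_{B_{\Lambda r}(x_0)}\big(u_j(x,t-r)-p_0\cdot x\big)=o(r)\quad\text{ as }r\to0.
\]
Corollary \ref{local} then gives \eqref{pointwise}. The limit $u$ is an inviscid solution, so it is Lipschitz in $(x,t)$. Thus (i) follows from Rademacher's theorem and dominated convergence. Statement (ii) follows from (i) and the Arzel\`a-Ascoli theorem. For (iii), take $u_j=u$ in \eqref{pointwise} and use that $\partial_tu=-H(Du)$ at points of differentiability.
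\end{proof}

\begin{cor}
Conclusions \textup{(i)} and \textup{(ii)} hold, as regards convergence in $L^q_{\mathrm{loc}}$, for $H(p)=(|p|^2-1)^2$ in every dimension.
\end{cor}
\begin{proof}
By Example \ref{examples} and \eqref{pointwise}, $Du_j\to Du$ almost everywhere on $\{|Du|\neq1\}$. The bounded functions $H(Du_j)=\eps_j\Delta u_j-\partial_tu_j$ converge to $-\partial_tu=H(Du)$ in the sense of distributions, hence weakly-$*$ in $L^\infty$. So $\int_EH(Du_j)\to0$ for every bounded measurable set $E\subset\{|Du|=1\}$. It follows that $\|Du_j\|_{L^2(E)}\to\|Du\|_{L^2(E)}$, and the weak convergence of $Du_j$ in $L^2(E)$ is strong.
\end{proof}

\begin{rem}
The field $v_\eps=Du_\eps$ solves the system $\partial_tv+D(H(v))=\eps\Delta v$. Theorem \ref{conv} gives the strong convergence of $v_\eps$ for all bounded curl-free data. For uniformly convex $H$ this goes back to S.N. Kruzhkov \cite{K}, and rates are given in \cite{CGM}.
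\end{rem}

\subsection{A rate of convergence for Lipschitz data}\label{sec;rate}
We use a theorem of J.R. Dorronsoro \cite{Dor}. For a function $f$, let
\[
\beta_f(x,r)^2=r^{-n-2}\min_{A\text{ affine}}\int_{B_r(x)}|f-A|^2.
\]
Then $\int_{\R^n}\int_0^\infty\beta_f(x,r)^2\,\frac{dr}r\,dx\leq C_n\|Df\|_{L^2}^2$ for all $f\in H^1(\R^n)$.

\begin{thm}\label{rate}
Assume that all slopes in $\overline B_L$ are nondegenerate. There is $\alpha'=\alpha'(H,L)>0$ such that, for every ball $B$, every $T>0$ and every $L$-Lipschitz datum $u_0$,
\[
\|Du_\eps-Du\|_{L^1(B\times(0,T))}\leq C|\log\eps|^{-\alpha'},\qquad0<\eps\leq\tfrac12,
\]
where $C$ depends only on $H,L,B,T$.
\end{thm}
\begin{proof}
Put $\beta(x,t,r)=\beta_{u(\cdot,t)}(x,\Lambda r)$. Apply Dorronsoro's inequality to a cut-off of $u(\cdot,t)-u(0,t)$ and integrate in $t$. We find a radius $r\in[\eps^{1/4},\eps^{1/8}]$ such that
\[
\int_0^T\!\!\int_B\beta(x,t,r)^2\,dx\,dt\leq\frac C{|\log\eps|}.
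\]
The slope of the minimizing affine function $A$ is a weighted average of $Du(\cdot,t)$, so it lies in $\overline B_L$. Since $u(\cdot,t)-A$ is $2L$-Lipschitz, $|u(\cdot,t)-A|\leq Cr\beta^{2/(n+2)}$ on $B_{\Lambda r}(x)$. We apply Corollary \ref{local} with this slope to both $u$ and $u_\eps$, and use (P2). For almost every $x\in B$ and $r<t<T$,
\[
|Du_\eps-Du|(x,t)\leq C\Big(\beta(x,t-r,r)^{\frac2{n+2}}+\frac{\sqrt\eps}r\Big)^\alpha+Ce^{-r/(2\eps)}.
\]
The times $t\leq r$ contribute at most $Cr$ to the integral. H\"older's inequality gives the result with $\alpha'=\alpha/(n+2)$.
\end{proof}

\section{Qualitative properties and the role of nondegeneracy}

\subsection{A Liouville-type theorem}\label{sec;lio}
The Liouville theorems in \cite{CGM,K} are derived from semiconcavity and need only a one-sided growth condition. The next result assumes a two-sided condition and no convexity.

\begin{thm}\label{lio}
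Let $\eps\geq0$ and let $p$ be admissible. Let $u$ be a solution of $\partial_tu-\eps\Delta u+H(Du)=0$ in $\R^n\times(-\infty,0)$ with bounded gradient, such that
\[
u(x,t)-p\cdot x+tH(p)=o(|x|+|t|)\quad\text{ as }|x|+|t|\to\infty.
\]
Then $u(x,t)-p\cdot x+tH(p)$ is constant.
\end{thm}
\begin{proof}
Fix $t<0$ and let $r\to\infty$ in Corollary \ref{local}. This gives $Du(\cdot,t)=p$, and the equation gives $\partial_tu=-H(p)$.
\end{proof}

\begin{rem}\label{panov}
If $H(0)=0$ and $0$ is admissible, Theorem \ref{main} and (P1) show that every Lipschitz periodic solution converges uniformly to a constant as $t\to\infty$. The rate is algebraic if $0$ is nondegenerate. E.Yu. Panov proved such a decay in one dimension \cite{Panov1} and for convex $H$ \cite{Panov2}. In those two cases it suffices that $H$ be linear on no segment centred at the origin.
\end{rem}

\subsection{A counterexample}
If $H$ is affine on a segment, plane waves carry oscillations of $Du$ for all times. In one dimension this is the only obstruction to compactness. We show that in the plane there are others. In particular, the criterion recalled in Remark \ref{panov} does not extend to nonconvex Hamiltonians.

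\begin{thm}\label{counter}
Let $n=2$ and $H(p)=(|p|^2-2p_1)^2(|p|^2-2p_2)^2$. Every slope has type at most $8$, so $H$ is affine on no segment. Nevertheless, $H(Dv)=0$ has a nonconstant, periodic, Lipschitz viscosity solution $v$. Consequently, the conclusions of Theorems \ref{main}, \ref{conv} and \ref{lio} fail at the slope $0$.
\end{thm}
\begin{proof}
The leading term of $H$ is $|p|^8$, which gives the first assertion. For $x_1\geq-1$ let
\[
f(x_1,x_2)=x_1+2-\sqrt{(x_1+2)^2+x_2^2}.
\]
This function is smooth and satisfies $|Df|^2=2\partial_1f$. Moreover $-x_2^2/2\leq f\leq0$, and $f=0$ only for $x_2=0$. On the square $S=[-1,1]^2$ define
\[
v(x)=\max\{f(x_1,x_2-1),\ f(x_1,x_2+1),\ f(x_2,x_1-1),\ f(x_2,x_1+1)\}.
\]
Then $-\frac12\operatorname{dist}(x,\partial S)^2\leq v(x)\leq0$, and $v<0$ in the interior of $S$. We extend $v$ periodically.

Since $H\geq0$, the function $v$ is a supersolution. On $\partial S$ it is differentiable with $Dv=0$, and $H(0)=0$. Inside $S$, any supergradient of $v$ is the gradient of one of the four smooth functions above, and $H$ vanishes there. Hence $v$ is also a subsolution.

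Finally, the stationary solutions $v(jx)/j$ converge uniformly to $0$, while their gradients do not converge to $0$ in $L^1_{\mathrm{loc}}$.
\end{proof}

\begin{rem}
In this example $H$ vanishes to second order on two circles, which consist of degenerate slopes. Thus the zero-length condition in Definition \ref{nondeg}-(iii) cannot be replaced by finite type alone.

The same function $v$, regarded as independent of two further variables, is a solution for the Hamiltonian $H(p)+p\cdot q+|q|^8$ on $\R^2\times\R^2$. Here the origin has finite type and an invertible Hessian. The second alternative in Definition \ref{nondeg}-(ii) therefore does not extend to dimension four.
\end{rem}

\appendix
\section{Standard properties of viscosity solutions}
We collect the known facts used above.
\begin{itemize}
\item[(P1)] For $\eps\geq0$ and $L$-Lipschitz $u_0$, problem \eqref{hj} has a unique solution, and $|Du_\eps|\leq L$. For two solutions with the same viscosity, the function $t\mapsto\sup_x(u_\eps-\tilde u_\eps)(x,t)$ is nonincreasing. For $\eps=0$, the speed of propagation is at most $\max_{\overline B_L}|DH|$. See \cite{CIL,L82}.
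\item[(P2)] For the same $L$-Lipschitz datum, $\|u_\eps(t)-u(t)\|_{L^\infty(\R^n)}\leq C_nL\sqrt{\eps t}$. See \cite{CGM,CL,Evans}.
\item[(P3)] For $\eps>0$ the solution is smooth for $t>0$, and $|D^2u_\eps|\leq C(H,L)/\eps$ for $t\geq\eps$. This follows from interior parabolic estimates \cite{LSU} applied to $u_\eps(\eps x,\eps t)/\eps$.
\item[(P4)] Let $w_1$ be a Lipschitz subsolution and $w_2$ a Lipschitz supersolution of $\partial_tw+G(Dw)=0$. Then $U(x,x',t)=w_1(x,t)-w_2(x',t)$ is a subsolution of $\partial_tU+G(D_xU)-G(-D_{x'}U)=0$. See \cite[Section 8]{CIL}.
\item[(P5)] Let $\overline G$ be convex and superlinear, and let $O$ be bounded, open and convex. Let $V$ be a Lipschitz supersolution of $\partial_tV+\overline G(DV)=0$ in $O\times(t-\bar\tau,t)$. Then, for $y_0\in O$,
\[
V(y_0,t)\geq\min\Big\{V(y,t-\tau)+\tau\,\overline G^{\,*}\Big(\frac{y_0-y}\tau\Big)\Big\},
\]
where the minimum is over $y\in\overline O$ and $\tau\in(0,\bar\tau]$ with $y\in\partial O$ or $\tau=\bar\tau$. Indeed, the right-hand side is the Hopf-Lax formula with the values of $V$ on the parabolic boundary. It defines a subsolution which does not exceed $V$ on that boundary, so the comparison principle applies. See \cite{L82}.
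\end{itemize}

\end{document}
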